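\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{keylemma}{Key Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\D}{\mathsf{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ind}{\operatorname{index}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\RR}{\operatorname{RR}}
\newcommand{\ti}[1]{\widetilde{#1}}

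\begin{document}
\title{The Dirac operator of a singular symplectic quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dolbeault-Dirac operator on the principal stratum of a compact symplectic quotient by a compact connected Lie group, with its incomplete reduced metric. Nothing is assumed about the singularities, and the invariant compatible almost complex structure is arbitrary. We prove that this operator is essentially self-adjoint, that it has compact resolvent, and that its index is the Riemann-Roch number which Meinrenken and Sjamaar defined by desingularization. Hence quantization commutes with reduction at every level of the moment map, with the reduced space quantized by its own Dirac operator. The same holds for deformed Dirac operators on non-compact manifolds with proper moment map. For compact K\"ahler manifolds the kernels agree in each degree.
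\end{abstract}

\maketitle

\section*{Introduction}

This article is about the reduced side of the principle that quantization commutes with reduction. Let a compact connected Lie group $G$ act on a symplectic manifold $M$, with moment map $\mu$ and prequantum line bundle $L$. An invariant compatible almost complex structure determines a Dirac operator $\D_M$. If $M$ is compact and $0$ is a regular value of $\mu$, it also determines a Dirac operator $\D_X$ on the compact orbifold $X=\mu^{-1}(0)/G$. The Guillemin-Sternberg conjecture \cite{GS}, proved by Meinrenken \cite{Me} (see also \cite{TZ}), is the identity
\begin{equation}\label{eq:QR}
\ind(\D_M)^G=\ind(\D_X).
\end{equation}
We show that \eqref{eq:QR} holds, exactly as written, when $0$ is a singular value.

The left-hand side is by now understood in great generality. For non-compact $M$ with proper moment map it is defined by deforming $\D_M$ along the orbits \cite{Br,MZ,Pa}. Loizides, Rodsphon and Song \cite{LRS} factored the index of such deformed Dirac operators as a Kasparov product, and proposed KK-theory as a common framework for the subject; see also \cite{Ro}. Such a framework calls for a K-cycle on $X$.

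The right-hand side is less satisfactory. The levels at which one reduces are dictated by the representations of $G$, and they are often singular. Already the circle acting on $\bC^4$ with weights $(1,1,-1,-1)$ produces a cone over $S^2\times S^3$, and in general $X$ is a stratified space of arbitrary depth \cite{SL}. Meinrenken and Sjamaar \cite{MS} proved \eqref{eq:QR} after replacing $X$ by an orbifold, either Kirwan's partial desingularization \cite{Ki} or a nearby quotient. For circle actions, Delarue, Ioos and Ramacher \cite{DIR} gave a Riemann-Roch formula on the singular quotient. In the K\"ahler case one can use sheaf cohomology \cite{Sj,Te,Zh}. None of these results concerns the operator $\D_X$, although it is still defined on the principal stratum. Boeijink, Landsman and van Suijlekom \cite{BLS} did use $\D_X$ to quantize a singular quotient, and showed that quantization then commutes with reduction for the conjugation action on $T^*G$. We know of no earlier result of this kind for general compact quotients.

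The difficulty is that the reduced metric is incomplete and has unbounded curvature. On such a space a Dirac operator may have many self-adjoint extensions, with different indices. This happens for $\db+\db^*$ on a surface with a cone point of angle greater than $2\pi$. The index theory of stratified spaces \cite{Ch,AG} works under spectral conditions on the links, which here would have to be verified for every representation of every compact group. The $L^2$ theory of $\db$ on singular spaces, developed by Pardon and Stern \cite{PS} and by Br\"uning and Lesch \cite{BL}, requires an integrable complex structure and a Fubini-Study or conformally conic metric.

Our main result (Theorem \ref{thm:main}) is that whenever $X$ is compact, \emph{$\D_X$ is essentially self-adjoint, has compact resolvent, and has the same index as the Dirac operator of the partial desingularization}. So the right-hand side of \eqref{eq:QR} counts the square-integrable solutions of $\D_X\alpha=0$, with no boundary condition to choose.

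The proof rests on the observation that the Nijenhuis tensor, unlike the curvature, stays bounded under reduction. The K\"ahler identities then show that $\D_X\alpha$ controls the whole exterior derivative $d\alpha$ (the Key Lemma in Section \ref{S1}). At small scales, forms in the domain of $\D_X$ therefore look like conjugates of holomorphic forms on a linear quotient. The possible growth rates of those are integers, and invariant theory bounds them from below. This takes the place of any spectral information about the links.

The theorem of Meinrenken and Sjamaar is an input to \eqref{eq:QR}, and we do not give a new proof of it. What is new is the analysis on $X$, and the convergence of the resolvents as a blow-up shrinks.

The article is organized in the following way.

$\bullet$ \emph{Section \ref{S1}} defines $\D_X$, proves the Key Lemma and describes local charts.

$\bullet$ \emph{Section \ref{S2}} studies holomorphic forms on linear quotients, and deduces a Hardy inequality and a Rellich lemma on $X$.

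$\bullet$ \emph{Section \ref{S3}} makes the Hardy inequality uniform along a shrinking blow-up, and proves the main result.

$\bullet$ \emph{Section \ref{S4}} applies it to deformed Dirac operators, to K-homology and to K\"ahler manifolds.

$\bullet$ \emph{Appendix \ref{SA}} supplies an additional estimate for strata of real codimension two.

\medskip
\textbf{Notation.} The group $G$ is compact and connected, with Lie algebra $\g$. Metrics, almost complex structures and connections on a $G$-manifold are invariant. We write $\|\cdot\|$ for the $L^2$-norm on the regular part of a quotient, and $\|\cdot\|_\Omega$ for the norm over a subset $\Omega$. The index of an odd self-adjoint operator is the graded dimension of its kernel. We fix a smooth function $\chi\colon\bR\to[0,1]$ which is $0$ on $(-\infty,2]$ and $1$ on $[3,\infty)$. The constant $C$ may change from line to line.

\section{The Dirac operator of a symplectic quotient}\label{S1}

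Let $(M,\omega)$ be a Hamiltonian $G$-manifold, not necessarily compact, with moment map $\mu$. Put $Z=\mu^{-1}(0)$ and $X=Z/G$. Let $J$ be a compatible almost complex structure, with metric $g$ and Nijenhuis tensor $N_J$.

\subsection{Reduced structures, and a key lemma}
For $z\in Z$, let $H$ be the identity component of the stabilizer $G_z$, and let $\m$ be a $G_z$-invariant complement to $\h$ in $\g$. The symplectic slice is the unitary representation of $G_z$
\[
V=(\g\cdot z\oplus J\g\cdot z)^\perp=U\oplus W,\qquad U=V^H,\quad W=V\ominus U.
\]
Let $Z_W=\{w\in W:\omega(\xi w,w)=0\text{ for all }\xi\in\h\}$. The local normal form (see \cite{SL}) identifies a neighborhood of $G\cdot z$ with a neighborhood of the zero section in $G\times_{G_z}(\m^*\times V)$, in such a way that
\begin{equation}\label{eq:normal}
Z\simeq G\times_{G_z}(\{0\}\times U\times Z_W).
\end{equation}
We call $z$ \emph{regular} if $Z_W=\{0\}$, and \emph{singular} otherwise. A non-zero vector of $W$ has a stabilizer of smaller dimension than $H$. So $z$ is regular exactly when the dimension of the stabilizer is constant near $z$ in $Z$. The regular points form a manifold $Z^\reg$, open and dense in $Z$, and $X^\reg=Z^\reg/G$ is a symplectic orbifold with isotropy groups $G_z/H$. The principal stratum of $X$ is the complement in $X^\reg$ of suborbifolds of real codimension at least two.

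At a regular point we have $T_zZ=\g\cdot z\oplus U$, and $U$ is $J$-invariant. Hence the quotient of the metric $g|_{Z^\reg}$ is compatible with the reduced symplectic form $\omega_X$. We call it the \emph{reduced metric}, and write $J_X$ for its almost complex structure.

\begin{definition}
An equivariant Hermitian bundle with connection $(E,\nabla)$ on $M$ \emph{descends} if its moment $\xi\mapsto\nabla_{\xi_M}-\mathcal L_\xi$, $\xi\in\g$, vanishes on $Z$.
\end{definition}

The trivial bundle descends, and so does a prequantum line bundle, by Kostant's formula. If $E$ descends, then $H$ acts trivially on $E_z$, and $E$ induces an orbifold bundle $E_X$ with connection on $X^\reg$. We denote its exterior covariant derivative by $d$, and the curvature of $\nabla$ by $F$.

\begin{definition}
A \emph{test form} is an element of $C_c^\infty(X^\reg,\wedge^{0,\bullet}T^*X\otimes E_X)$. The \emph{Dirac operator of $X$} is the symmetric operator $\D_X=\sqrt2(\db+\db^*)$ on test forms, graded by the parity of the degree.
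\end{definition}

\begin{lemma}\label{lem:nij}
For $z\in Z^\reg$, the Nijenhuis tensor of $J_X$ and the curvature of $E_X$ at the image of $z$ have norm at most $|N_J(z)|$ and $|F(z)|$ respectively.
\end{lemma}

\begin{proof}
Lift two $(1,0)$ vector fields on $X^\reg$ to sections of $U\otimes\bC$ over $Z^\reg$, and extend them locally to $(1,0)$ vector fields on $M$. Their bracket is tangent to $Z^\reg$, and its orthogonal projection to $U\otimes\bC$ is the lift of the bracket on $X^\reg$. This projection commutes with $J$. Taking $(0,1)$ parts, we see that $N_{J_X}$ is the projection of $N_J|_U$. The curvature of $E_X$ is $F|_U$.
\end{proof}

\begin{keylemma}
Suppose that $|N_J|\le b$ and $|F|\le b$ on $Z$. There is a constant $C$, depending only on $b$, $\dim M$ and the rank of $E$, such that every test form satisfies
\[
C^{-1}\big(\|\alpha\|+\|d\alpha\|\big)\le\|\alpha\|+\|\D_X\alpha\|\le C\big(\|\alpha\|+\|d\alpha\|\big).
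\]
\end{keylemma}

\begin{proof}
Write $d=\partial+\db+\tau+\bar\tau$ on $X^\reg$, where $\tau$ and $\bar\tau$ have bidegrees $(2,-1)$ and $(-1,2)$. They are bundle maps, linear in the Nijenhuis tensor, so they are bounded by Lemma \ref{lem:nij}. Two components of $d^2=F$ are
\[
\partial\db+\db\partial+\tau\bar\tau+\bar\tau\tau=F^{1,1},\qquad
\db^2+\partial\bar\tau+\bar\tau\partial=F^{0,2}.
\]
Let $\Lambda$ be the adjoint of multiplication by $\omega_X$. The identities $[\Lambda,\partial]=i\db^*$ and $[\Lambda,\db]=-i\partial^*$ hold on any almost K\"ahler manifold (see \cite{CW}). They hold with coefficients too, as one sees in a unitary frame whose connection form vanishes at a given point.

Both $\Lambda$ and $\bar\tau$ annihilate forms of type $(0,\bullet)$. Therefore $\Lambda\partial\alpha=i\db^*\alpha$ and $\Lambda\partial\db\alpha=i\db^*\db\alpha$, and
\[
\partial^*\partial\alpha=i\Lambda\db\partial\alpha-i\db\Lambda\partial\alpha
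=\db^*\db\alpha+\db\db^*\alpha+i\Lambda(F^{1,1}-\bar\tau\tau)\alpha.
\]
With $Q=\|\db\alpha\|^2+\|\db^*\alpha\|^2$, this gives $\big|\|\partial\alpha\|^2-Q\big|\le C\|\alpha\|^2$. Next, $\db^2\alpha=F^{0,2}\alpha-\bar\tau\partial\alpha$, so
\[
\big|\tfrac12\|\D_X\alpha\|^2-Q\big|\le2\,|\langle\db^2\alpha,\alpha\rangle|\le C\|\alpha\|\big(\|\alpha\|+\|\partial\alpha\|\big).
\]
Finally $\|d\alpha\|^2=\|\partial\alpha\|^2+\|\db\alpha\|^2+\|\tau\alpha\|^2$. Thus both norms in the statement are equivalent to $(\|\alpha\|^2+Q)^{1/2}$.
\end{proof}

\subsection{Slice charts}\label{ss:slice}
By \eqref{eq:normal}, near the image of $z$ the space $X$ is the quotient by the finite group $G_z/H$ of
\[
X'=U\times Z_W/H,
\]
which is the symplectic quotient of $V$ by $H$. We call $X'$ a \emph{slice chart}.

\begin{lemma}\label{lem:slice}
The pull-back to $X'$ of the reduced metric of $X$ is the reduced metric of a compatible almost complex structure $J'$, defined near $0$ in $V$. The value $J'(v)$ is a smooth function of $v$ and $J(v)$.
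\end{lemma}

\begin{proof}
Regard $V$ as the submanifold $\{[1,0,v]\}$ of the model. For $y\in T_vV$ put $|y|'=\min_{\xi\in\m}|y+\xi\cdot v|$. This is a smooth $G_z$-invariant metric. Restricting it to the zero level and dividing by $H$ gives the reduced metric of $X$, because $\g=\m\oplus\h$.

At a point $v$ of the zero level, the symplectic form of the model is the direct sum of the standard forms on $\m\oplus\m^*$ and on $V$. So $V$ is the linear reduction of $T_vM$ by the isotropic subspace $\m\cdot v$, and the metric $|\cdot|'$ is compatible at $v$. Let $J'$ be obtained from $|\cdot|'$ by polar decomposition. This changes nothing on the zero level.
\end{proof}

We always give $V$ the Hermitian structure defined by $J'(0)$. Since $H$ acts trivially on $E_z$, the bundle $E|_V$ has an $H$-invariant unitary frame near $0$. Its connection form is smooth, and is basic on the zero level, so it is bounded in the reduced metric. Consequently, in local estimates for $\|\alpha\|+\|d\alpha\|$ we may take $E$ to be the trivial line bundle.

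\section{Holomorphic forms and a Hardy inequality}\label{S2}

In this section $E$ is the trivial line bundle.

\subsection{Holomorphic forms on a linear quotient}\label{ss:cone}
Let $V=U\oplus W$ be the slice at a singular point, with its constant complex structure, and put $r(u,w)=|w|$. The regular part of $X'$ is a K\"ahler product $U\times\cC$, where $\cC$ is the regular part of $Z_W/H$. Scalar multiplication gives a holomorphic action of $\bC^*$ on $\cC$, and $\lambda\in\bC^*$ multiplies lengths by $|\lambda|$.

By the Kempf-Ness theorem, $Z_W/H$ is homeomorphic to the normal affine variety $A=\operatorname{Spec}\bC[W]^H$. The homeomorphism maps the principal stratum biholomorphically onto a Zariski open subset of the smooth locus; see \cite{Sj}. Let $n=\dim_\bC A\ge1$, and set
\begin{equation}\label{eq:a}
a=1\quad\text{if }n\ge2,\qquad\qquad a=\tfrac12\quad\text{if }n=1.
\end{equation}

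A holomorphic $q$-form $\beta$ on $\cC$ has \emph{weight} $k\in\bZ$ if $\lambda^*\beta=\lambda^k\beta$ for all $\lambda\in\bC^*$. In that case there is a constant $c(\beta)\in[0,\infty]$ such that
\begin{equation}\label{eq:growth}
\|r^{-a}\beta\|^2_{\{s<r<t\}}=c(\beta)\int_s^tr^{p-1}\,dr,\qquad p=2(k+n-q-a).
\end{equation}

\begin{lemma}\label{lem:weight}
If $n\ge2$ and $0<c(\beta)<\infty$, then $k\ge q$. In particular $p\ge2$.
\end{lemma}

For $q=n$ this is the known bound for the degrees in the canonical module of a ring of invariants; compare \cite{Kn}.

\begin{proof}
Embed $A$ in an affine space by generators of $\bC[W]^H$, and let $\omega'$ be the Euclidean K\"ahler form. The generators have bounded gradient on bounded subsets of $W$, so $\omega'\le C\omega_X$ on bounded subsets of $\cC$. Up to a constant factor, the $L^2$ density of $\beta$ is $i^{q^2}\beta\wedge\bar\beta\wedge\omega_X^{n-q}$, and this expression is monotone in the K\"ahler form. Hence $\beta$ is locally square-integrable for $\omega'$ away from the vertex. It therefore extends holomorphically to the smooth locus of $A$. (If the vertex is a smooth point, use Hartogs' theorem and $n\ge2$.)

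The variety $A$ has rational singularities by Boutot's theorem \cite{Bo}. Kebekus and Schnell \cite{KS} proved that on such a variety, every holomorphic form on the smooth locus extends to any resolution $\ti A$. Since $W$ is smooth and $\ti A\to A$ is proper, the dominant rational map $W\dashrightarrow\ti A$ is a morphism outside a subset of codimension two. So the pull-back of $\beta$ extends to a non-zero holomorphic $q$-form of weight $k$ on $W$. Its coefficients are homogeneous polynomials of degree $k-q$.
\end{proof}

\begin{lemma}\label{lem:three}
Let $B\subset U$ be a ball and let $R>2$. Every closed square-integrable $(0,q)$-form $\alpha$ on the subset $B\times\{1/R<r<R\}$ of $U\times\cC$ satisfies
\[
\|r^{-a}\alpha\|^2_{B\times\{1\le r\le2\}}\le\frac2R\,\|r^{-a}\alpha\|^2_{B\times\{1/R<r<R\}}.
\]
\end{lemma}

\begin{proof}
The form $\bar\alpha$ is holomorphic. In unitary coordinates on $U$, write it as an orthogonal sum $\sum_Idu_I\wedge\beta_I(u)$. For almost every $u$, each $\beta_I(u)$ is a square-integrable holomorphic form on an annulus in $\cC$. Decompose it in Fourier modes under $S^1\subset\bC^*$. The modes are holomorphic and are orthogonal on each level set of $r$. The $k$-th mode extends to a form of weight $k$ on $\cC$.

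It is thus enough to treat a single form as in \eqref{eq:growth}. We have $|p|\ge1$, by Lemma \ref{lem:weight} if $n\ge2$, and because $p$ is an odd integer if $n=1$. For $p\ge1$ the function $r^{p-1}$ is non-decreasing, so its integral over $[1,2]$ is at most $1/(R-1)$ times its integral over $[1,R]$. For $p\le-1$, substitute $1/r$ for $r$ and compare $[1/2,1]$ with $[1/2,R]$ in the same way.
\end{proof}

\subsection{Rellich lemma and Hardy inequality}
We now pass from the linear model to $X$ by rescaling, in the manner of Simon's three-annulus argument \cite{Si}. The induction requires us to let the almost complex structure vary. Let $J_j$ be compatible structures on $M$ which converge to $J$ smoothly on compact sets. Their reduced metrics converge smoothly on $X^\reg$. Being quotient metrics, they also converge in the bi-Lipschitz sense over every compact subset of $X$.

\begin{proposition}\label{prop:rellich}
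Let $z\in Z$, with image $x\in X$.
\begin{enumerate}
\item[(a)] Let $\alpha_j$ be smooth forms on the regular part of a fixed neighborhood of $x$. Suppose that $\alpha_j$ has type $(0,q)$ for $J_j$, that each $\alpha_j$ vanishes near the singular set, and that $\|\alpha_j\|+\|d\alpha_j\|$ is bounded. Then a subsequence converges in $L^2$ on a neighborhood of $x$.
\item[(b)] Suppose that $z$ is singular. There are a neighborhood of the origin in the slice chart $X'$ and a constant $C$ such that, for large $j$, every test form for $J_j'$ supported in this neighborhood satisfies
\begin{equation}\label{eq:hardy}
\|r^{-a}\alpha\|\le C\,\|r^{1-a}d\alpha\|.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
On forms of type $(0,q)$ the operator $d$ has injective symbol, since the $(1,q)$ part of $\eta\wedge\alpha$ is $\eta^{1,0}\wedge\alpha$. At a regular point, (a) therefore follows from the interior elliptic estimate and the usual Rellich lemma.

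We argue by induction on $\dim H$, for all groups, manifolds and sequences at once. If $\dim H=0$, then $z$ is regular. Let $z$ be singular. By Lemma \ref{lem:slice} we may replace $M$ by the $H$-manifold $V$. Points with $r>0$ have stabilizers of smaller dimension, so (a) is known at those points.

For $u\in U$, $s>0$ and $R>2$, consider the subsets of $X'$
\[
P=B(u,s)\times\{s\le r\le2s\},\qquad P^*=B(u,2s)\times\{s/R<r<Rs\}.
\]
We claim that for each $R$ there is a $\delta>0$ such that, whenever $|u|<\delta$, $s<\delta$ and $j>1/\delta$, every test form for $J'_j$ satisfies
\begin{equation}\label{eq:box}
\|r^{-a}\alpha\|^2_P\le\frac4R\,\|r^{-a}\alpha\|^2_{P^*}+\frac1\delta\,\|r^{1-a}d\alpha\|^2_{P^*}.
\end{equation}
Suppose not, and take counterexamples of a fixed degree along a sequence $\delta\to0$. Pull them back by the maps $v\mapsto u+sv$, which commute with $H$, and divide the metrics by $s^2$. The three terms of \eqref{eq:box} are multiplied by a common factor. So we may assume that $u=0$, that $s=1$, and that the almost complex structures converge smoothly to the constant structure $J'(0)$. Normalize the left-hand side to be $1$. Then
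\[
\|r^{-a}\alpha\|^2_{P^*}\le R/4,\qquad \|d\alpha\|_{P^*}\to0 .
\]
Since $r>0$ on $P^*$, a subsequence converges in $L^2$ on every compact subset of $P^*$, including those which meet the singular set. The limit is a closed $(0,q)$-form on the regular part, with $\|r^{-a}\alpha\|_P^2=1$ and $\|r^{-a}\alpha\|^2_{P^*}\le R/4$. This contradicts Lemma \ref{lem:three}, and proves the claim.

Let $s$ run over the powers of $2$, and for each $s$ let $u$ run over a lattice of mesh proportional to $s$, so that the sets $P$ cover $\{r>0\}$. Each point lies in at most $C_0\log R$ of the sets $P^*$, where $C_0$ depends only on $\dim U$. Choose $R$ with $4C_0\log R\le R/2$. If $\alpha$ is supported close enough to the origin, then \eqref{eq:box} applies to every $P$ which meets its support. Summing gives
\[
\|r^{-a}\alpha\|^2\le\tfrac12\|r^{-a}\alpha\|^2+C\|r^{1-a}d\alpha\|^2.
\]
The left-hand side is finite, because a test form vanishes near $\{r=0\}$. This proves (b).

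To prove (a) at $z$, apply (b) to $\phi\alpha_j$, where $\phi$ is an invariant cut-off function equal to $1$ near the origin. As $a\le1$, we get $\|\phi\alpha_j\|_{\{r<t\}}\le Ct^a$, uniformly for large $j$. On each set $\{r\ge t\}$ a subsequence converges, by induction. A diagonal argument finishes the proof.
\end{proof}

\section{Blow-ups and the index}\label{S3}

From now on $Z$ is compact and $E$ descends.

\subsection{Review of the partial desingularization}
We recall the construction of \cite[Section 4]{MS}. The \emph{strata} of $Z$ are the connected components of the sets of points whose stabilizer algebras are conjugate to a given one. In \eqref{eq:normal}, the stratum through $z$ is $G\times_{G_z}U$. If there are singular points, then there is a closed singular stratum $Z_1$.

The stratum $Z_1$ lies in a locally closed invariant symplectic submanifold $S$, whose normal space at $z\in Z_1$ is isomorphic to $W$. A Hermitian structure on the normal bundle gives a tubular neighborhood $\cN$ of $S$ with a circle action which rotates the fibres. This action commutes with $G$ and has moment map $r^2/2$, where $r$ is the norm in the fibres. Replace $M$ by a small neighborhood of $Z$. The \emph{blow-up} $M_\varepsilon$ is the symplectic cut obtained by removing $\{r<\varepsilon\}$ and dividing $\{r=\varepsilon\}$ by the circle. The bundle $E$ is pulled back by the blow-down map. We write $X_\varepsilon$ for the symplectic quotient of $M_\varepsilon$.

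\begin{theorem}[Meinrenken-Sjamaar \cite{MS}]\label{thm:MS}
After finitely many such blow-ups the zero level has no singular points, so that its quotient $\ti X$ is a compact orbifold. The number $\RR(X,E):=\ind(\D_{\ti X})$ does not depend on the choices. If $M$ is compact and $L$ is a prequantum line bundle, then $\RR(X,L)=\ind(\D_M)^G$.
\end{theorem}

We adapt the choices to $J$. By the equivariant Darboux-Weinstein theorem, the differential along $Z_1$ of the embedding of the model neighborhood may be prescribed. We arrange that at each $z\in Z_1$ the symplectic normal space of $S$ is the subspace $W\subset T_zM$, and that the circle acts on it by the scalars of $J$. Then $g$ is circle-invariant at the points of $Z_1$.

At $z\in Z_1$ we use the local normal form for the group $G\times S^1$. It gives a slice chart in which the circle acts by scalars on $W$ and $r=|w|$, as in Section \ref{S2}. In particular, on $Z$ the distance to $Z_1$ is $O(r)$. The numbers $n$ and $a$ are constant along $Z_1$.

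\subsection{Metrics on the blow-up}\label{ss:metrics}
We need structures on $M_\varepsilon$ for which the constant in the Key Lemma is independent of $\varepsilon$. We first make $J$ and $\nabla$ circle-invariant near $S$.

Let $\bar g$ be the average of $g$ over the circle. Let $J_\varepsilon$, with metric $g_\varepsilon$, be the compatible structure obtained by polar decomposition from
\[
\bar g+\chi(r/\varepsilon)(g-\bar g).
\]
It is circle-invariant for $r\le2\varepsilon$ and equals $J$ for $r\ge3\varepsilon$. On $Z$ we have $g-\bar g=O(r)$. Hence the first derivatives of $J_\varepsilon$, and with them its Nijenhuis tensor, are bounded on $Z$ uniformly in $\varepsilon$.

We may assume that $\cN$ lies in a $G\times S^1$-invariant tubular neighborhood of $Z_1$. Radial parallel transport identifies $E$ there with the pull-back of $E|_{Z_1}$. This lifts the circle action to $E$. The pulled-back connection $\bar\nabla$ has zero moment for $G\times S^1$, and the one-form $\nabla-\bar\nabla$ vanishes at the points of $Z_1$. Therefore
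\[
\nabla_\varepsilon=\bar\nabla+\chi(r/\varepsilon)(\nabla-\bar\nabla)
\]
descends, and its curvature is bounded on $Z$ uniformly in $\varepsilon$.

Next we perform the cut. Let $\Sigma$ be the open unit disc, with action-angle coordinates $t\in[0,1/2)$ and $\theta$. Give it the K\"ahler metric $f(t)\,dt^2+f(t)^{-1}d\theta^2$. Here $f$ is positive, equals $1/(2t)$ near $0$, and extends smoothly by zero to $t\ge1/2$. Let $\Sigma_\varepsilon$ be $\Sigma$ with its metric and symplectic form multiplied by $\varepsilon^2$. The part $\{r<\sqrt2\,\varepsilon\}$ of $M_\varepsilon$ is the circle quotient of the level set $\{r^2=\varepsilon^2(1+2t)\}$ in $\cN\times\Sigma_\varepsilon$, and we give it the reduced metric. Let $K$ generate the circle action on $\cN$. On $\{r>\varepsilon\}$ the reduced metric is
\begin{equation}\label{eq:cut}
g_\varepsilon+f_\varepsilon\,(r\,dr)^2-\frac{f_\varepsilon}{1+f_\varepsilon|K|^2}\,g_\varepsilon(K,\cdot)^2,
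\qquad f_\varepsilon=\frac1{\varepsilon^2}\,f\Big(\frac{r^2-\varepsilon^2}{2\varepsilon^2}\Big).
\end{equation}
It therefore extends smoothly by $g_\varepsilon$ to the rest of $M_\varepsilon$. The connection $\nabla_\varepsilon$ is basic for the circle where $r\le2\varepsilon$, so it induces a connection on the pull-back of $E$ to $M_\varepsilon$.

The complex structure of $\Sigma_\varepsilon$ is integrable. By Lemma \ref{lem:nij}, applied to the circle action on $\cN\times\Sigma_\varepsilon$, the Nijenhuis tensor and the curvature are uniformly bounded on the zero level of $M_\varepsilon$. Let $\D_\varepsilon$ be the Dirac operator of $X_\varepsilon$. We have obtained:

\begin{lemma}\label{lem:uniform}
The Key Lemma holds for $\D_\varepsilon$ with a constant independent of $\varepsilon$. Outside $\{r\le3\varepsilon\}$, the spaces $X_\varepsilon$ and $X$ and their Dirac operators coincide.
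\end{lemma}

\subsection{A uniform Hardy inequality}
Apply the construction above, with $\varepsilon=1$, to the Hermitian vector space $W$. By \eqref{eq:cut}, the result $\ti W$ is the total space of $\cO(-1)\to\bP(W)$, with a K\"ahler metric which agrees with that of $W$ for $r\ge2$. This metric is the orthogonal sum of a fixed rotation-invariant metric on the fibres and of $r^2$ times the Fubini-Study metric on the horizontal spaces. Here $r=1$ on the zero section.

On the zero level the $H$-orbits are horizontal, and a non-zero vector has the same stabilizer algebra as the line it spans. So the regular part $\ti\cC$ of the quotient of $\ti W$ is a holomorphic orbifold line bundle over the regular part $Y$ of the quotient of $\bP(W)$. Its metric is the orthogonal sum of the same fibre metric and of $r^2g_Y$. It coincides with $\cC$ for $r\ge2$.

\begin{lemma}\label{lem:core}
There is a constant $c$ with the following property. For $R\ge12$, every closed square-integrable $(0,q)$-form $\alpha$ on the subset $B\times\{r<R\}$ of $U\times\ti\cC$ satisfies
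\[
\|r^{-a}\alpha\|^2_{B\times\{r\le6\}}\le\frac cR\,\|r^{-a}\alpha\|^2_{B\times\{r<R\}}.
\]
\end{lemma}

\begin{proof}
As in Lemma \ref{lem:three}, it suffices to treat a holomorphic form $\beta$ of weight $k$ on $\ti\cC$. Fix $y\in Y$. In an orbifold chart, choose a holomorphic frame of the line bundle which has unit length and vanishing connection form at $y$. Let $\zeta$ be the fibre coordinate. Along the fibre over $y$ we have
\[
\beta=\beta'(\zeta)+d\zeta\wedge\beta''(\zeta),
\]
where $\beta'$ and $\beta''$ are holomorphic functions with values in $\wedge^{\bullet,0}T^*_yY$. On $\{r\le7\}$, the $L^2$ density of $\beta$ is comparable to $|\beta'|^2+|\beta''|^2$ times the product of Lebesgue measure and the volume of $Y$. The constants do not depend on $y$. The function $|\beta'|^2+|\beta''|^2$ is subharmonic, so its circular means increase. Integrating over $Y$, we get
\[
\|r^{-a}\beta\|^2_{\{r\le6\}}\le C\,\|r^{-a}\beta\|^2_{\{6\le r\le7\}},
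\]
with $C$ independent of $\beta$.

On $\{r\ge2\}$ formula \eqref{eq:growth} applies, and now $p\ge1$. For $n\ge2$ this is Lemma \ref{lem:weight}. For $n=1$, the form is a multiple of $\zeta^k$ with $k\ge0$ or of $\zeta^{k-1}d\zeta$ with $k\ge1$, and then $p=2k+1$ or $p=2k-1$ respectively. So the integral over $\{6\le r\le7\}$ is at most $1/(R-6)$ times the integral over $\{6\le r<R\}$.
\end{proof}

\begin{proposition}\label{prop:uniform}
There are $r_0>0$ and $C$ such that, for all small $\varepsilon$, every test form on $X_\varepsilon$ satisfies
\[
\|r^{-a}\alpha\|_{\{r<r_0\}}+\|d\alpha\|\le C\big(\|\alpha\|+\|\D_\varepsilon\alpha\|\big).
\]
\end{proposition}

\begin{proof}
The term $\|d\alpha\|$ is bounded by Lemma \ref{lem:uniform}. Compactly supported $G\times S^1$-invariant smooth functions on $\cN$ induce functions on $X_\varepsilon$ with uniformly bounded gradient. In an $H\times S^1$-invariant frame on a slice, the connection forms of $\nabla_\varepsilon$ are uniformly bounded too. Since $Z_1$ is compact, it suffices to prove \eqref{eq:hardy}, uniformly for small $\varepsilon$, for scalar test forms on the blow-up of a slice chart which are supported over a small neighborhood of the origin.

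The form $\chi(r/2\varepsilon)\alpha$ is a test form on $X'$. Proposition \ref{prop:rellich}(b) for the constant sequence $J$ gives
\begin{equation}\label{eq:outer}
\|r^{-a}\alpha\|^2\le C_1\big(\|r^{1-a}d\alpha\|^2+\|r^{-a}\alpha\|^2_{\{r\le6\varepsilon\}}\big),
\end{equation}
with $C_1$ independent of $\varepsilon$. To control the last term, put
\[
P=B(u,\varepsilon)\times\{r\le6\varepsilon\},\qquad P^*=B(u,2\varepsilon)\times\{r<R\varepsilon\}.
\]
We claim that for each $R\ge12$ there is a $\delta>0$ such that, for $|u|<\delta$ and $\varepsilon<\delta$,
\begin{equation}\label{eq:inner}
\|r^{-a}\alpha\|^2_P\le\frac{2c}R\,\|r^{-a}\alpha\|^2_{P^*}+\frac1\delta\,\|r^{1-a}d\alpha\|^2_{P^*}.
\end{equation}
Otherwise, take counterexamples of a fixed degree with $\delta\to0$, and rescale by $v\mapsto u+\varepsilon v$. The structures $J'_\varepsilon(u+\varepsilon v)$ converge smoothly on compact sets to $J'(0)$, and they are circle-invariant for $r\le2$. Quotient metrics can be formed in stages, so passing to the slice commutes with the cut. After cutting with $\Sigma_1$, we thus have compatible structures on a fixed open subset of $U\times\ti W$ which converge smoothly to the product structure. Normalize the left-hand side of \eqref{eq:inner} to be $1$. By Proposition \ref{prop:rellich}(a) for the $H$-manifold $U\times\ti W$, a subsequence converges in $L^2$ on compact subsets of $P^*$. The limit is a closed $(0,q)$-form with $\|r^{-a}\alpha\|^2_P=1$ and $\|r^{-a}\alpha\|^2_{P^*}\le R/(2c)$. This contradicts Lemma \ref{lem:core}.

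Sum \eqref{eq:inner} over $u$ in a lattice of mesh proportional to $\varepsilon$. The sets $P^*$ overlap at most $C_2$ times, where $C_2$ depends only on $\dim U$. Choose $R\ge\max(12,4cC_1C_2)$, and then shrink the neighborhood according to $\delta$. The last term of \eqref{eq:outer} is absorbed in the left-hand side, at the cost of a multiple of $\|r^{1-a}d\alpha\|^2$.
\end{proof}

\subsection{Self-adjointness and the index}
We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $M$ be a Hamiltonian $G$-manifold whose zero level is compact. Let $J$ be any compatible almost complex structure, and let $E$ be a bundle which descends.
\begin{enumerate}
\item[(a)] The operator $\D_X$ is essentially self-adjoint on the smooth forms with compact support in the principal stratum of $X$.
\item[(b)] Its closure has compact resolvent.
\item[(c)] $\ind(\D_X)=\RR(X,E)$.
\end{enumerate}
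\end{theorem}

\begin{proof}
Let $\D$ be the closure of $\D_X$ on test forms. The complement of the principal stratum in $X^\reg$ has real codimension at least two. Logarithmic cut-off functions therefore approximate each test form, in the graph norm, by forms supported in the principal stratum. So (a) amounts to the self-adjointness of $\D$. By the Key Lemma and Proposition \ref{prop:rellich}(a), the inclusion of $\dom\D$ in $L^2$ is compact. So (b) will follow from (a).

We use induction on the number of blow-ups in Theorem \ref{thm:MS}. If there is none, $X$ is a compact orbifold and the theorem is standard. Otherwise we may assume that it holds for $X_\varepsilon$. Thus the closure of $\D_\varepsilon$, denoted by the same symbol, is self-adjoint with compact resolvent and has index $\RR(X,E)$. Proposition \ref{prop:uniform} extends by continuity to its domain.

Choose $\varepsilon_j\to0$. By Lemma \ref{lem:uniform}, the spaces of square-integrable forms on $X$ and on all the $X_{\varepsilon_j}$ are closed subspaces of the graded Hilbert space
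\[
\mathcal H=L^2(X)\oplus\bigoplus_jL^2\big(X_{\varepsilon_j}\cap\{r\le3\varepsilon_j\}\big).
\]

\emph{Claim. If $\alpha_j\in\dom\D_{\varepsilon_j}$ and $\|\alpha_j\|+\|\D_{\varepsilon_j}\alpha_j\|$ is bounded, then a subsequence converges in $\mathcal H$ to an element $\alpha$ of $\dom\D$.}

Let $\eta$ be an invariant smooth function which vanishes near $Z_1$. For large $j$, the forms $\eta\alpha_j$ lie in $\dom\D$ and are bounded in the graph norm. So they have a subsequence which converges in $L^2$. By Proposition \ref{prop:uniform}, $\|\alpha_j\|_{\{r<t\}}\le Ct^a$ for $t<r_0$. A diagonal argument gives a subsequence of $\alpha_j$ converging in $\mathcal H$ to some $\alpha\in L^2(X)$. The graph of $\D$ is weakly closed, so $\eta\alpha\in\dom\D$ for every such $\eta$. By lower semicontinuity, the distributions $\D_X\alpha$ and $d\alpha$ on $X^\reg$ are square-integrable, and so is $r^{-a}\alpha$ near $Z_1/G$.

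If $n\ge2$, then $\alpha/r$ is square-integrable near $Z_1/G$. Take $\eta_k=\chi(kr)$, for which $|d\eta_k|\le C/r$. If $n=1$, then $\alpha/(r\log r)$ is square-integrable near $Z_1/G$, by Lemma \ref{lem:codimtwo}. Take $\eta_k=\chi(k/|\log r|)$, for which $|d\eta_k|\le C/(r|\log r|)$. In both cases we extend $\eta_k$ by $1$ away from $Z_1$. The supports of $1-\eta_k$ shrink to $Z_1/G$ as $k\to\infty$, so $|d\eta_k|\,\alpha\to0$ in $L^2$ by dominated convergence. Hence $\eta_k\alpha\to\alpha$ and $\D(\eta_k\alpha)\to\D_X\alpha$. This proves the claim.

Let $T_j^\pm$ be the resolvent $(\D_{\varepsilon_j}\pm i)^{-1}$, extended by zero to $\mathcal H$. Let $\varphi_j$ converge weakly in $\mathcal H$, and let $\varphi$ be the component of its limit in $L^2(X)$. By the claim, a subsequence of $T_j^\pm\varphi_j$ converges to some $\alpha\in\dom\D$. Pairing with test forms on $X$ shows that $(\D\pm i)\alpha=\varphi$. Taking constant sequences, we see that $\D+i$ and $\D-i$ are surjective. Hence $\D$ is self-adjoint, which proves (a) and (b).

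Let $T^\pm$ be $(\D\pm i)^{-1}$, extended by zero. The limit $\alpha$ above is necessarily $T^\pm\varphi$. Since $T^\pm$ is compact, $(T_j^\pm-T^\pm)\varphi_j\to0$ whenever $\varphi_j$ converges weakly, and the same holds along any subsequence. Therefore
\[
\|T_j^\pm-T^\pm\|\longrightarrow0 .
\]
Choose $\lambda>0$ outside the spectrum of $\D^2$. As $T_j^+T_j^-\to T^+T^-$ in norm, the spectral projections of $\D_{\varepsilon_j}^2$ for $[0,\lambda]$ converge in norm to that of $\D^2$. These projections are even and of finite rank, so their graded ranks agree for large $j$. The non-zero eigenvalues contribute nothing to a graded rank. Thus $\ind\D=\ind\D_{\varepsilon_j}=\RR(X,E)$.
\end{proof}

\section{Applications}\label{S4}

We now write $\D_X$ for the self-adjoint closure. Its kernel is the space of all square-integrable solutions of $\D_X\alpha=0$ on the principal stratum.

\subsection{Quantization commutes with reduction}
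Let $L$ be a prequantum line bundle on $M$. For a dominant weight $\lambda$, let $\pi_\lambda$ be the irreducible representation and $\cO_\lambda$ the coadjoint orbit. The reduced space $X_\lambda$ is the symplectic quotient at $0$ of $M\times\cO_\lambda^-$, where the minus sign denotes the opposite K\"ahler structure. Let $\D_{X_\lambda}$ be its Dirac operator, with coefficients in the reduced prequantum line bundle.

\begin{corollary}\label{cor:QR}
If $M$ is compact, then
\[
\ind(\D_M)=\sum_\lambda\ind(\D_{X_\lambda})\,\pi_\lambda .
\]
Suppose instead that $M$ is complete, that $\mu$ is proper, and that the vector field generated by $\mu\colon M\to\g^*\simeq\g$ has a compact zero set. Then the same formula holds for the index of the deformed Dirac operator $\D_{f\mu}$ of \cite{Br,LRS}, with the sign conventions of \cite{MZ}.
\end{corollary}

\begin{proof}
In the compact case, the multiplicity of $\pi_\lambda$ is the Meinrenken-Sjamaar number of $X_\lambda$, by Theorem \ref{thm:MS} for $M\times\cO^-_\lambda$. In the non-compact case, the index of $\D_{f\mu}$ is that of a transversally elliptic symbol \cite[Theorem 5.5]{Br}. Ma and Zhang \cite{MZ} and Paradan \cite{Pa} proved that the multiplicities of the latter are again the Meinrenken-Sjamaar numbers. (They define these through nearby generic levels, which is equivalent by \cite{MS}.) In both cases, apply Theorem \ref{thm:main}(c).
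\end{proof}

Meinrenken and Sjamaar also show that $\RR(X,\bC)$ is the Todd genus of $M$, when $M$ is compact and connected and $X$ is not empty. So the untwisted operator $\D_X$ then has index equal to the Todd genus of $M$.

\subsection{The K-homology class of a singular quotient}
Let $C^\infty(X)$ be the algebra of restrictions to $Z$ of invariant smooth functions on $M$. Let $\kappa\colon\ti X\to X$ be the composite blow-down map.

\begin{corollary}
The triple $(C^\infty(X),L^2(X),\D_X)$ is an even spectral triple, and so defines a class $[\D_X]\in K^0(C(X))$. Rationally, this class equals $\kappa_*[\D_{\ti X}]$.
\end{corollary}

\begin{proof}
The algebra $C^\infty(X)$ is dense in $C(X)$. Its elements preserve test forms and have bounded gradient, hence bounded commutators with $\D_X$. Together with Theorem \ref{thm:main}, this gives the first assertion \cite{BJ}.

The group $K_0(C(X))$ is generated by smooth invariant projection-valued functions $e$ defined near $Z$. The range of $e$, with the connection $e\circ d$, has zero moment. The pairing of $[e]$ with $[\D_X]$ is the index of the Dirac operator with coefficients in $E\otimes\operatorname{range}(e)$. By Theorem \ref{thm:main}(c), it equals the pairing of $\kappa^*[e]$ with $[\D_{\ti X}]$. Since $X$ is a compact polyhedron, these pairings determine the class rationally.
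\end{proof}

\subsection{K\"ahler quotients}
When $J$ is integrable, the identity of indices refines to an isomorphism in each degree. Given Theorem \ref{thm:main}, the argument is the duality argument of Pardon and Stern \cite{PS}.

\begin{theorem}
Let $M$ be compact, connected and K\"ahler, with prequantum line bundle $L$. For every $q$, the space of square-integrable $(0,q)$-forms in the kernel of $\D_X$ is isomorphic to $H^q(M,L)^G$.
\end{theorem}

\begin{proof}
By \cite{Sj}, $X$ is the normal projective variety given by geometric invariant theory. Invariant holomorphic sections of $L$ define a coherent sheaf $\mathcal F$ on it, and $H^q(X,\mathcal F)\simeq H^q(M,L)^G$ by Teleman's theorem \cite{Te}. We may assume that $X$ is not empty; let $\ell$ be its complex dimension.

The holomorphic slice theorem \cite{Sj} presents $X$ locally as a finite quotient $\rho\colon A'\to A'/\Gamma$. Here $\Gamma=G_z/H$, and $A'$ is open in $\operatorname{Spec}\bC[V]^H$. In this chart $\mathcal F=(\rho_*\cO_{A'}\otimes L_z)^\Gamma$. Over $A'$, the bundle $L_X$ has a holomorphic frame whose norm is continuous and positive. The logarithm of this norm provides a locally bounded potential for $\omega_X$.

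Work on the principal stratum, and let $\db_{\min}$ be the closure of $\db$ on compactly supported forms. Since $\db^2=0$, the operator $\sqrt2(\db_{\min}+(\db_{\min})^*)$ is self-adjoint. By Theorem \ref{thm:main} it is $\D_X$, and so it has discrete spectrum. The Hodge star therefore identifies the degree $q$ part of $\ker\D_X$ with the dual of the cohomology, in degree $\ell-q$, of the following complex. Its elements are the $L_X^*$-valued $(\ell,\bullet)$-forms $\gamma$ with $\gamma\in L^2$ and $\db\gamma\in L^2$.

This is the complex of global sections of a complex of fine sheaves on $X$, and we claim that the latter is exact in positive degrees. Intersect $A'$ with a small ball, and remove the analytic subset lying over the non-principal strata. The resulting manifold admits a complete K\"ahler metric. On such a manifold, Demailly's theorem \cite{De} solves $\db$ in $L^2$ for $(\ell,k)$-forms with $k\ge1$. It applies to any K\"ahler metric, and to any line bundle whose curvature dominates that metric. The bounded potential lets us arrange the curvature condition without changing the $L^2$ spaces. Averaging over $\Gamma$ proves the claim.

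It follows that the degree $q$ part of $\ker\D_X$ is $H^{\ell-q}(X,\mathcal K)^*$, where $\mathcal K$ is the sheaf of locally square-integrable holomorphic $\ell$-forms with values in $L_X^*$. By \cite{Bo}, $A'$ has rational singularities. So it is Cohen-Macaulay, and its dualizing sheaf $K_{A'}$ consists of the locally square-integrable holomorphic top forms. Thus $\mathcal F$ is Cohen-Macaulay, and by duality for the finite map $\rho$,
\[
\mathcal K=(\rho_*K_{A'}\otimes L_z^*)^\Gamma=\mathcal{H}om(\mathcal F,K_X).
\]
These local identifications agree on overlaps, since on the principal stratum they are the tautological one. Serre duality gives $H^{\ell-q}(X,\mathcal K)^*\simeq H^q(X,\mathcal F)$.
\end{proof}

\appendix

\section{Strata of codimension two}\label{SA}

When $n=1$, inequality \eqref{eq:hardy} fails for $a=1$, as it does on $\bR^2$. The following substitute was used in the proof of Theorem \ref{thm:main}. We keep the notation of Section \ref{S3}.

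\begin{lemma}\label{lem:codimtwo}
Suppose that $n=1$ along $Z_1$. If $\alpha$ is a $(0,\bullet)$-form on $X^\reg$ with $\alpha\in L^2$ and $d\alpha\in L^2$, then $\alpha/(r\log r)$ is square-integrable near $Z_1/G$.
\end{lemma}

\begin{proof}
We may assume that $\alpha$ is scalar and is supported in a small neighborhood of the origin in a slice chart. Since $n=1$, the complement of the vertex in $Z_W/H$ is a single $\bC^*$-orbit, so it equals $\cC$. For a unit vector $w_0\in Z_W$, the map $\zeta\mapsto[\zeta w_0]$ is a finite covering $\bC^*\to\cC$. We pull everything back to $U\times\bC^*$, and write $\zeta=re^{i\theta}$.

The reduced metric at $(u,\zeta)$ is obtained by restricting the metric of $J'(u,\zeta w_0)$ to the subspace $U\oplus\bC w_0\oplus\h\cdot e^{i\theta}w_0$, and dividing by the last summand. Its coefficients in the coordinates $(u,\zeta)$ are therefore smooth functions of $(u,r,\theta)$ up to $r=0$. Our choice of circle action gives $J'(u,0)=J_U(u)\oplus i$ for some almost complex structure $J_U$ on $U$. Let $J^\flat=J_U\oplus i$ be the product structure on $U\times\bC$. Then $J_X-J^\flat=O(r)$, and its derivatives of order $k$ in $(u,\zeta)$ are $O(r^{1-k})$.

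The interior elliptic estimate for $d$, on balls of radius comparable to $r$, gives
\[
\|r\nabla\alpha\|\le C\big(\|\alpha\|+\|r\,d\alpha\|\big)<\infty,
\]
where $\nabla$ is now the Euclidean derivative. Let $\alpha^\flat$ be the $(0,\bullet)$ part of $\alpha$ for $J^\flat$. Then $|\alpha-\alpha^\flat|\le Cr|\alpha|$, and
\[
|d\alpha^\flat|\le|d\alpha|+C\big(|\alpha|+r|\nabla\alpha|\big).
\]
So $d\alpha^\flat$ is square-integrable. Consider the terms of $d\alpha^\flat$ which contain $d\zeta$. They show that every coefficient $h$ of $\alpha^\flat$ satisfies $h\in L^2$ and $\partial_\zeta h\in L^2$ on $U\times\bC^*$.

For almost every $u$, the function $h(u,\cdot)$ differs from the conjugate Cauchy transform of $\partial_\zeta h(u,\cdot)$ by a square-integrable antiholomorphic function on the punctured disc. Such a function has a removable singularity. Hence $h(u,\cdot)$ belongs to the Sobolev space $H^1_0$ of the unit disc. The logarithmic Hardy inequality in the plane gives
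\[
\int\frac{|h(u,\cdot)|^2}{r^2\log^2r}\le4\int|\nabla_\zeta h(u,\cdot)|^2=16\int|\partial_\zeta h(u,\cdot)|^2 .
\]
Integrate over $u$, and use that $|\alpha|\le2|\alpha^\flat|$ for small $r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} P. Albin and J. Gell-Redman, \emph{The index formula for families of Dirac type operators on pseudomanifolds}, J. Differential Geom. \textbf{125} (2023), 207--343.

\bibitem{BJ} S. Baaj and P. Julg, \emph{Th\'eorie bivariante de Kasparov et op\'erateurs non born\'es dans les $C^*$-modules hilbertiens}, C. R. Acad. Sci. Paris \textbf{296} (1983), 875--878.

\bibitem{BLS} J. Boeijink, K. Landsman and W. van Suijlekom, \emph{Quantization commutes with singular reduction: cotangent bundles of compact Lie groups}, Rev. Math. Phys. \textbf{31} (2019); arXiv:1508.06763.

\bibitem{Bo} J.-F. Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. \textbf{88} (1987), 65--68.

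\bibitem{Br} M. Braverman, \emph{Index theorem for equivariant Dirac operators on noncompact manifolds}, K-Theory \textbf{27} (2002), 61--101.

\bibitem{BL} J. Br\"uning and M. Lesch, \emph{K\"ahler-Hodge theory for conformal complex cones}, Geom. Funct. Anal. \textbf{3} (1993), 439--473.

\bibitem{Ch} J. Cheeger, \emph{On the Hodge theory of Riemannian pseudomanifolds}, Proc. Sympos. Pure Math. \textbf{36} (1980), 91--146.

\bibitem{CW} J. Cirici and S. O. Wilson, \emph{Topological and geometric aspects of almost K\"ahler manifolds via harmonic theory}, Selecta Math. (N.S.) \textbf{26} (2020).

\bibitem{DIR} B. Delarue, L. Ioos and P. Ramacher, \emph{A Riemann-Roch formula for singular reductions by circle actions}, arXiv:2302.09894.

\bibitem{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

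\bibitem{GS} V. Guillemin and S. Sternberg, \emph{Geometric quantization and multiplicities of group representations}, Invent. Math. \textbf{67} (1982), 515--538.

\bibitem{KS} S. Kebekus and C. Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. \textbf{34} (2021), 315--368.

\bibitem{Ki} F. Kirwan, \emph{Partial desingularisations of quotients of nonsingular varieties and their Betti numbers}, Ann. of Math. \textbf{122} (1985), 41--85.

\bibitem{Kn} F. Knop, \emph{Der kanonische Modul eines Invariantenrings}, J. Algebra \textbf{127} (1989), 40--54.

\bibitem{LRS} Y. Loizides, R. Rodsphon and Y. Song, \emph{A KK-theoretic perspective on deformed Dirac operators}, arXiv:1907.06150.

\bibitem{MZ} X. Ma and W. Zhang, \emph{Geometric quantization for proper moment maps: the Vergne conjecture}, Acta Math. \textbf{212} (2014), 11--57.

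\bibitem{Me} E. Meinrenken, \emph{Symplectic surgery and the Spin$^c$-Dirac operator}, Adv. Math. \textbf{134} (1998), 240--277.

\bibitem{MS} E. Meinrenken and R. Sjamaar, \emph{Singular reduction and quantization}, Topology \textbf{38} (1999), 699--762.

\bibitem{Pa} P.-E. Paradan, \emph{Formal geometric quantization II}, Pacific J. Math. \textbf{253} (2011), 169--211.

\bibitem{PS} W. Pardon and M. Stern, \emph{$L^2$-$\bar\partial$-cohomology of complex projective varieties}, J. Amer. Math. Soc. \textbf{4} (1991), 603--621.

\bibitem{Ro} R. Rodsphon, \emph{A KK-theoretic perspective of quantization commutes with reduction}, arXiv:2011.00643.

\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.

\bibitem{Sj} R. Sjamaar, \emph{Holomorphic slices, symplectic reduction and multiplicities of representations}, Ann. of Math. \textbf{141} (1995), 87--129.

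\bibitem{SL} R. Sjamaar and E. Lerman, \emph{Stratified symplectic spaces and reduction}, Ann. of Math. \textbf{134} (1991), 375--422.

\bibitem{Te} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. \textbf{152} (2000), 1--43.

\bibitem{TZ} Y. Tian and W. Zhang, \emph{An analytic proof of the geometric quantization conjecture of Guillemin-Sternberg}, Invent. Math. \textbf{132} (1998), 229--259.

\bibitem{Zh} W. Zhang, \emph{Holomorphic quantization formula in singular reduction}, Commun. Contemp. Math. \textbf{1} (1999), 281--293.

\end{thebibliography}

\end{document}
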